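\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm e}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

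\title{The exact lower tail of the smallest singular value\\ of random combinatorial matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be an $n\times n$ matrix whose rows are independent and uniform among the $0/1$ vectors with exactly $d$ ones, where $p=d/n$ stays away from $0$ and $1$. We prove that, uniformly in $\eps\ge0$,
\[
\bP\Big\{s_n(Q)\le \eps\sqrt{\tfrac{p(1-p)}{n}}\Big\}=(1+o(1))\Big(1-e^{-\eps-\eps^2/2}+\tbinom n2\tbinom nd^{-1}+np^n+n(1-p)^n\Big).
\]
In particular, for $d=n/2$ the matrix is singular with probability $(\sqrt{\pi/8}+o(1))\,n^{5/2}2^{-n}$. The earlier bounds of Tran and of Jain, Sah and Sawhney lose a constant factor in the Gaussian term and an exponential factor in the singularity term.

The main step is a local limit theorem for the inner product of one row with the normal vector to the other rows. It holds jointly with boundedly many other linear statistics of the row, and down to the scale $n^{1+o(1)}/\binom nd$.
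\end{abstract}

\section{Introduction}

The smallest singular value $s_n(A)=\min_{|v|=1}|Av|$ of a discrete $n\times n$ random matrix can be tiny for two reasons. The matrix may be close to singular by chance, as a Gaussian matrix sometimes is. It may also be exactly singular because of a coincidence among a few rows or columns. For a basic model with dependent entries, we show that these two mechanisms account for the whole lower tail.

\subsection{Random matrices with independent entries}

For an $n\times n$ standard Gaussian matrix $\Gamma_n$, Edelman \cite{Ed} proved that
\begin{equation}\label{edelman}
\lim_{n\to\infty}\bP\{s_n(\Gamma_n)\le\eps/\sqrt n\}=F(\eps):=1-e^{-\eps-\eps^2/2},
\end{equation}
and Tao and Vu \cite{TV} showed that this limit is universal. For standardized i.i.d.\ subgaussian entries, Rudelson and Vershynin \cite{RV} bounded the same probability by $C\eps+e^{-cn}$. Sah, Sahasrabudhe and Sawhney \cite{SSS} replaced $C$ by $1+o(1)$. For sign matrices the constant $1$, conjectured by Spielman and Teng, was obtained by He and Cheng \cite{HC} and by Gong \cite{Gong}.

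Tikhomirov \cite{Tik} proved that a sign matrix is singular with probability $(1/2+o(1))^n$. Recently Hu, Song and Wu \cite{HSW} established the lower tail bound $C\eps+(2+o(1))n^22^{-n}$, whose second term is sharp. Building on their method, Gong \cite{Gong} obtained $\eps+2^{-n+o(n)}$, whose first term is sharp.

\subsection{Random matrices with dependent entries}

Fix $p_0\in(0,1/2]$ and let $p_0n\le d\le(1-p_0)n$. Throughout,
\[
p=d/n,\qquad q=1-p,\qquad \sigma=\sqrt{pq},\qquad M=\tbinom nd .
\]
The \emph{slice} is the set of vectors in $\{0,1\}^n$ with $d$ ones, and $Q$ is the matrix whose rows $R_1,\dots,R_n$ are independent uniform points of the slice. Results for independent entries do not pass to $Q$ by conditioning, since the row sums are correct with probability only $n^{-(1/2+o(1))n}$.

For $d=n/2$, Nguyen \cite{Ng} conjectured that $Q$ is singular with probability $(1/2+o(1))^n$. After work of Ferber, Jain, Luh and Samotij \cite{FJLS} and of Jain \cite{Jain}, Tran \cite{Tran} proved that $\bP\{s_n(Q)\le\eps/\sqrt n\}\le C\eps+2e^{-cn}$. Jain, Sah and Sawhney \cite{JSS} then confirmed the conjecture through the bound
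\begin{equation}\label{jss}
\bP\{s_n(Q)\le\eps/\sqrt n\}\le C_\eta\,\eps+(1/2+\eta)^n\qquad(\eta>0\text{ fixed}).
\end{equation}
Li, Litvak and Yu \cite{LLY} showed that $s_n(Q)$ is typically also $O(n^{-1/2})$.

Our main result determines the probability in \eqref{jss} asymptotically, for every $\eps$.

\begin{thm}\label{main}
Let $\beta_n=\binom n2/M+np^n+nq^n$. As $n\to\infty$,
\[
\bP\Big\{s_n(Q)\le\frac{\sigma\eps}{\sqrt n}\Big\}=(1+o(1))\big(F(\eps)+\beta_n\big),
\]
uniformly in $\eps\ge0$ and in $p_0n\le d\le(1-p_0)n$.
\end{thm}

{\bf Remark.} (1) For $d=n/2$ the theorem reads
\[
\bP\{s_n(Q)\le\eps/\sqrt n\}=(1+o(1))\Big(1-e^{-2\eps-2\eps^2}+\sqrt{\pi/8}\;n^{5/2}2^{-n}\Big).
\]
Thus the constants in \cite{Tran} and in \eqref{jss} can be replaced by $2+o(1)$, which is optimal.

(2) The terms of $\beta_n$ come from two equal rows and from a constant column. These two causes exchange dominance at $|d-n/2|=\frac34\log n+O(1)$.

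(3) For $d=n/2$, Lemmas \ref{local} and \ref{tail} also give the next term of the singularity probability:
\[
\bP\{Q\text{ is singular}\}=\tbinom n2\Big(\tbinom n{n/2}^{-1}+(e+e^{-1}+o(1))2^{-n}\Big).
\]

(4) To our knowledge, neither the limit law of $s_n(Q)$ nor the polynomial order of the singularity probability was known. We are also not aware of a formula that is sharp in both terms for sign matrices.

\subsection{The main tools}

Let $\Delta_i$ be the distance from $R_i$ to the span of the other rows, and let $B$ consist of the first $n-1$ rows of $Q$. A matrix has a \emph{column relation} if some nontrivial combination of at most $K$ of its columns is a multiple of the all-ones vector $\one$. The constant $K=K(p_0)\ge2$ is fixed in Proposition \ref{spread}. Let $\cC$ be the event that $Q$ has a column relation. Fix $\gamma\in(0,1/2)$ and put
\[
t_0=n^{1+\gamma}/M .
\]

\begin{thm}[Distances]\label{distances}
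For every event $\cF$ determined by $B$ and every $\eps\ge0$,
\[
\bP\{\Delta_n\le\eps,\ \cF,\ \cC^c\}\le C(\eps+t_0)\big(\bP(\cF)+n^{-8}\big).
\]
\end{thm}

The scale $t_0$ is optimal up to the factor $n^\gamma$, because $R_n$ repeats an earlier row with probability about $n/M$. To reach it, we show that very high frequencies contribute almost nothing to the distribution of a linear statistic with random coefficients. Below, $x$ is a uniform point of the slice, $g$ is a standard Gaussian vector, and $\ex(s)=e^{2\pi is}$.

\begin{thm}[High frequencies]\label{high}
Fix $\gamma\in(0,1/2)$ and $\kappa,\eta,L>0$, and let $n$ be large. Let $\psi(s)=\int\widehat\psi(\theta)\ex(\theta s)\,d\theta$, where $|\widehat\psi|\le2$ and $\widehat\psi$ is supported on $e^{\kappa n}\le|\theta|\le M/n^{1+\gamma}$. For every complex function $a$ on the slice with $|a|\le1$, and every $y_0\in\bR^n$,
\[
\bP_g\Big\{\big|\bE_x\,a(x)\psi(\ip{x,y_0+g/\sqrt n})\big|\ge\eta\Big\}\le e^{-Ln}.
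\]
\end{thm}

Taking a moment of order $n/\log n$ of the high-frequency part is the method of Hu, Song and Wu \cite{HSW}, who reached the same polynomial precision for independent uniform entries. Gong \cite{Gong} used it with Gaussian coefficients. In \cite{HSW} the moment is estimated through a product over coordinates, which is not available on the slice. We count instead the points of the cube that lie near the span of a random set of rows.

The weight $a(x)$ turns Theorem \ref{high} into a joint local limit theorem. Combined with the sampling idea of Tao and Vu \cite{TV}, it reduces Theorem \ref{main}, even for exponentially small $\eps$, to a computation with a Gaussian matrix of bounded size.

\subsection{Organization and notation}

Section \ref{sec2} derives Theorems \ref{main} and \ref{distances} from Theorem \ref{high}, which is proved in Section \ref{sec3}. Section \ref{sec4} states what remains open.

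We write $|\cdot|$ for the Euclidean norm, $B_2^n$ for its unit ball, and $\|\cdot\|$, $\|\cdot\|_{\HS}$ for the operator and Hilbert--Schmidt norms. For an index set $T$, the vector $u_T$ agrees with $u$ on $T$ and vanishes elsewhere. Positive constants $C,c$ may change from line to line. They depend only on $p_0,\gamma$ and on parameters fixed in the statement at hand. We always assume that $n$ is large. Note that $e^{cn}\le M\le C2^n/\sqrt n$.

\section{The lower tail of the smallest singular value}\label{sec2}

We first compute the probability of the obvious causes of singularity. Sections \ref{sec:kernel} and \ref{sec:ball} treat the kernel of $B$ and prove Theorem \ref{distances}. Section \ref{sec:flat} shows that almost-null left vectors are spread out, and Section \ref{sec:final} compares $Q$ with a small Gaussian matrix.

\subsection{Standard estimates}

Put $\Phi(w)=\bE\,\ex(\ip{x,w})$. In the spirit of the combinatorial least common denominator of \cite{Tran}, define
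\[
\omega(w)=\Big(\frac1n\sum_{i<j}\dist(w_i-w_j,\bZ)^2\Big)^{1/2}.
\]
This function is even and subadditive, and $\omega(w)\le|w|$. We use the following facts.

\begin{itemize}
\item[(F1)] We have $\bP\{|\ip{x-p\one,w}|\ge s\}\le2\exp(-s^2/(8|w|^2))$ \cite[Lemma 2.1]{KST}. Let $A$ have $k$ independent rows distributed as $x$, and let $U$ be an $n\times l$ matrix with orthonormal columns. The usual net argument gives $\|(A-\bE A)U\|\le C\sqrt{k+l}$ with probability at least $1-e^{-2(k+l)}$.

\item[(F2)] Let $a$ be a point of the slice. An inequality of Roos \cite{Roos}, in the form quoted in \cite[Section 3.2]{Tran}, bounds $|\Phi(w)|$ by the $(n-1)/4$-th power of the average of $\cos^2(\pi(a_s-a_t)(w_i-w_j))$ over $s<t$ and $i<j$. Since $a_s\ne a_t$ for a proportion at least $2pq$ of the pairs, $|\Phi(w)|\le\exp(-c\,\omega(w)^2)$.

\item[(F3)] If $|w|$ is bounded, $\|w\|_\infty\to0$ and $\ip{w,\one}\to0$, then $\Phi(w)-\exp(-2\pi^2\sigma^2|w|^2)\to0$. This is the central limit theorem for sampling without replacement \cite{Haj}.

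\item[(F4)] The law of any $j\le n/2$ coordinates of $x$ has density at most $C$ with respect to $j$ independent Bernoulli$(p)$ variables. For bounded $j$ the density is $1+O(1/n)$. Both claims follow from the explicit binomial formula.

\item[(F5)] By Cramer's rule, a $0/1$ matrix with $j$ independent columns has smallest singular value at least $c_j>0$. A minimal dependent set of $j$ vectors with $0/1$ entries satisfies a relation with nonzero integer coefficients bounded by $C_j$.
\end{itemize}

\subsection{Local obstructions}

Let $\cR_j$ be the event that some $j$ or fewer rows of $Q$ are dependent. Thus $\cR_2$ is the event that two rows are equal. Put $\cO=\cC\cup\cR_2$. On $\cO$ the matrix $Q$ is singular, since $Qw=b\one$ implies $Q(w-\frac bd\one)=0$.

\begin{lem}\label{local}
We have $\bP(\cO)=(1+o(1))\beta_n$, and $\bP(\cR_j\setminus\cR_2)\le e^{-cn}/M$ for fixed $j$. If $d=n/2$, then $\bP(\cO)=\binom n2\big(M^{-1}+(e+e^{-1}+o(1))2^{-n}\big)$.
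\end{lem}

\begin{proof}
Let $p_*=\max(p,q)$. By the Bonferroni inequalities, $\bP(\cR_2)=\binom n2/M+O(n^4/M^2)$, and a constant column occurs with probability $n(p^n+q^n)+O(n^2p_*^{2n})$. Both occur with probability $O(n^3p_*^n/M)$.

A minimal relation on two columns says that they are equal or complementary. By (F4) this has probability $O(n^2(p^2+q^2)^n)$. We have
\[
p^2+q^2=\tfrac12\big(1+(2p_*-1)^2\big)=p_*-(1-p_*)(2p_*-1).
\]
Hence this probability is $O(n^22^{-n})$ if $2p_*-1\le n^{-1/2}$, and at most $e^{-c\sqrt n}p_*^n$ otherwise. In both cases it is $o(\beta_n)$.

By (F5) there are $O(n^K)$ possible minimal relations on three or more columns. A combination of at least three independent Bernoulli$(p)$ variables with nonzero coefficients has all atoms at most $\min(p^2+q^2,3p_*^3)\le p_*-c$. Indeed, we may condition on all but two or three variables, and at most three of the eight patterns of three variables give the same value. By (F4) these relations contribute at most $e^{-cn}p_*^n$. This proves the first claim.

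If $d=n/2$, two given columns are equal with probability $2^{-n}(1-\frac1{n-1})^n$, and complementary with probability $2^{-n}(1+\frac1{n-1})^n$. Intersections of two of the row or column coincidences above have total probability $O(n^54^{-n})$. The last claim follows.

Finally, a minimal relation among $3\le i\le j$ rows expresses one row as a combination of the others, with nonzero coefficients from a finite list. If those other rows had independent Bernoulli$(p)$ entries, each coordinate of the combination would lie outside $\{0,1\}$ with probability at least $p_0^2$. Conditioning on their sums costs a factor $(C\sqrt n)^j$. So the combination is a $0/1$ vector with probability at most $e^{-cn}$, and the remaining row equals it with probability at most $1/M$. A union bound completes the proof.
\end{proof}

\subsection{Decomposition of kernel vectors}\label{sec:kernel}

For $v\in\bR^n$, let $\lambda$ be the $\lceil n/2\rceil$-th smallest coordinate of $v$. Write $v=\lambda\one+v'+v''$, where $v'$ consists of the $K$ coordinates of $v-\lambda\one$ that are largest in absolute value. Put $\rho(v)=|v''|$. Since $|\lambda|\le\sqrt{2/n}\,|v|$, we have $\rho(v)\le3|v|$.

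\begin{defn}
Let $\Omega$ be the set of $v$ such that $|v|\le n^2$, $\frac12\le\rho(v)\le3$, and $\omega(\theta v)\ge c_1|\theta|$ for all $|\theta|\le c_1\sqrt n$.
\end{defn}

Every point of $\Omega$ is within distance $3$ of one of $\binom nK$ subspaces of dimension $K+1$. Hence $\Omega+B_2^n$ is covered by $n^{O(K)}$ balls of radius $5$.

\begin{prop}\label{spread}
There are constants $K,c_1$ such that the following holds with probability at least $1-e^{-n}$. If $B$ has no column relation, then every $v\in\ker B$ satisfies $|v|\le n^2\rho(v)/3$, and $v\in\Omega$ whenever $\frac12\le\rho(v)\le3$.
\end{prop}

\begin{proof}
We have $\lambda d\one+Bv'=-Bv''$ and $|Bv''|\le n\rho(v)$. In the absence of a column relation, (F5) gives $|\lambda d|+|v'|\le C_Kn\rho(v)$. This proves the first claim. For the second we may rescale so that $\rho(v)=1$. We shall choose $K$ large, then $\tau$ small, then $\delta$ small.

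Suppose that $|v_i-\lambda|\ge\tau/\sqrt n$ for at least $\delta n$ indices. All but $\delta n/2$ indices satisfy $|v_i-\lambda|\le2/\sqrt{\delta n}$. Pairing indices on opposite sides of the median gives at least $\delta n^2/16$ pairs with $\tau/\sqrt n\le|v_i-v_j|\le4/\sqrt{\delta n}$. Thus $\omega(\theta v)^2\ge\delta\tau^2\theta^2/16$ for $|\theta|\le\sqrt{\delta n}/8$, as required.

It remains to exclude the other case. Let $z$ be obtained from $v-\lambda\one$ by deleting the coordinates of $v''$ smaller than $\tau/\sqrt n$. Then $|v-\lambda\one-z|\le\tau$, $|z|\le 3n^2$, and $z$ has at most $\delta n+K$ nonzero coordinates. After removing the $K$ largest of them, the norm of $z$ lies in $[\frac12,1]$. In particular $\sum_i\min(z_i^2,1/K)\ge1/4$.

The Kolmogorov--Rogozin inequality \cite{Rog} states that, for independent $\xi_i$ and $0<r_i\le r$,
\[
\sup_b\bP\Big\{\Big|\sum\xi_i-b\Big|\le r\Big\}\le Cr\Big(\sum r_i^2\big(1-\sup_b\bP\{|\xi_i-b|\le r_i\}\big)\Big)^{-1/2}.
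\]
Taking $r_i=\min(|z_i|,K^{-1/2})/3$ on the support of $z$ and using (F4), we obtain
\begin{equation}\label{kr}
\sup_b\bP\{|\ip{x,z}-b|\le K^{-1/2}\}\le C/\sqrt K ,
\end{equation}
with $C$ independent of $K$. For small $\delta$, the set of all possible $z$ contains a $\tau$-net of size at most $n^{O(K)}\binom n{\lfloor\delta n\rfloor}(C/\tau)^{\delta n}\le e^n$.

By (F1) we may assume $\|B-\bE B\|\le C\sqrt n$. The range of $\bE B$ is spanned by $\one$. So $Bv=0$ implies $|Bz_0-b\one|\le C\tau\sqrt n$ for some net point $z_0$ and some $b\in\tau\bZ$ with $|b|\le n^3$. For small $\tau$, at least $n/2$ rows then satisfy $|\ip{R_i,z_0}-b|\le K^{-1/2}$. By \eqref{kr} this has probability at most $2^n(C/\sqrt K)^{n/2}\le e^{-3n}$. A union bound over $z_0$ and $b$ finishes the proof.
\end{proof}

Define $E_n=\bR^n$, and let $E_{j-1}$ be the hyperplane of $E_j$ orthogonal to $R_{n-j+1}$. If that row is orthogonal to all of $E_j$, choose a hyperplane by a fixed rule. Let $v_*$ be a unit vector spanning $E_1$. It is determined by $B$, lies in $\ker B$, and satisfies $\Delta_n\ge|\ip{R_n,v_*}|$.

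\begin{lem}[Delocalization]\label{deloc}
Fix $m\ge1$. With probability at least $1-n^{-10}$, every unit vector $w\in E_m$ satisfies $\|w\|_\infty+|\ip{w,\one}|\le n^{-c}$, and consequently $\rho(w)\ge1/2$.
\end{lem}

\begin{proof}
Let $P_j$ be the orthogonal projection onto $E_j$, and let $j_0=\lfloor n/2\rfloor$. By (F1), outside an event of probability $e^{-n}$, the average of the first $n-j_0$ rows is within distance $C$ of $p\one$. Then $|P_{j_0}\one|\le C$. Condition on such rows.

Let $z$ be $\one$ or a coordinate vector, and put $z_j=P_jz$. For $j\le j_0$ and $R=R_{n-j+1}$,
\[
|z_{j-1}|^2\le|z_j|^2-\ip{z_j,R}^2/|P_jR|^2,
\]
where $0/0=0$. Given the earlier rows, $\bE|P_jR|^2\le Cj$. For a unit vector $w\in E_j$ we have $|\ip{w,\one}|\le C$, so $\ip{w,R}$ has variance at least $c$ and, by (F1), fourth moment at most $C$. The Paley--Zygmund and Markov inequalities show that $|z_{j-1}|^2\le(1-c/j)|z_j|^2$ with conditional probability at least $c$.

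Therefore, for a fixed integer $s\ge m$ and $j>s$, the conditional expectation of $|z_{j-1}|^{2s}$ is at most $(1-c's/j)|z_j|^{2s}$, with $c'$ independent of $s$. Iterating gives $\bE|z_m|^{2s}\le C_sn^{-c's}$. Take $s$ large, and apply Markov's inequality to each of the $n+1$ choices of $z$. Finally, $\rho(w)\ge\dist(w,\bR\one)-2\sqrt K\|w\|_\infty$.
\end{proof}

\subsection{Small ball probabilities for normal vectors}\label{sec:ball}

Let $h_t(s)=t/(t^2+s^2)$ and $\cL_t(v)=\bE\,h_t(\ip{x,v})$. The function $t\cL_t(v)$ increases with $t$, and
\begin{equation}\label{cauchy}
\bP\{|\ip{x,v}|\le t\}\le2t\cL_t(v),\qquad h_t(s+s')\le2(1+s'^2/t^2)h_t(s).
\end{equation}
Given $\Lambda\ge1$, call $v$ \emph{$t$-regular} if $\cL_s(v)\le2\Lambda$ for all $s\ge t$. The next lemma is a volumetric form of Tikhomirov's inversion of randomness \cite{Tik}; compare \cite{Gong}.

\begin{lem}[Transfer]\label{transfer}
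Let $2^{-n}\le t\le1$ and $0<\eta\le1$. Let $\cY\subset\bR^n$ be a Borel set with $\bP\{y_0+g/\sqrt n\in\cY\}\le\varpi$ for all $y_0$. The probability that $\cY$ covers at least half the volume of $v+\eta tB_2^n$ for some $t$-regular $v\in\Omega\cap\ker B$ is at most $(C_0\Lambda/\eta)^n\varpi$, where $C_0$ depends only on $p_0$.
\end{lem}

\begin{proof}
Suppose $v$ is such a vector, and let $z$ be uniform in $\eta tB_2^n$. For each fixed $x$ we have $\bE\ip{x,z}^2\le t^2$. Hence $\bE|B(v+z)|^2\le nt^2$, and $\bE\cL_t(v+z)\le8\Lambda$ by \eqref{cauchy}. By Markov's inequality, a quarter of the ball consists of points $y\in\cY$ with $\cL_t(y)\le64\Lambda$ and $|By|^2\le8nt^2$.

For a fixed $y$ with $\cL_t(y)\le64\Lambda$, we have $\bE\exp(-\ip{x,y}^2/t^2)\le64\Lambda t$, and so
\[
\bP\{|By|^2\le8nt^2\}\le e^{8n}(64\Lambda t)^{n-1}.
\]
On the ball $y_0+5B_2^n$, the density of $y_0+g/\sqrt n$ is at least $C^{-n}/\vol(B_2^n)$. Thus $\cY\cap(\Omega+B_2^n)$ has volume at most $C^n\varpi\vol(B_2^n)$. By Fubini's theorem and Markov's inequality, the probability in question is at most $4(\eta t)^{-n}C^n\varpi\,e^{8n}(64\Lambda t)^{n-1}$. Now use $t\ge2^{-n}$.
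\end{proof}

Let $\varphi(s)$ be the sum of the two translates of $(\sin(\pi s)/\pi s)^2$ by $\pm\frac14$. Then $ch_1\le\varphi\le Ch_1$ and $|\varphi'|\le Ch_1$. Its Fourier transform $\widehat\varphi$ is continuous, bounded by $2$, and supported in $[-1,1]$. For $a\in\bR$ put $f_{t,a}(s)=t^{-1}\ex(as/t)\varphi(s/t)$. Fourier inversion gives
\begin{equation}\label{fourier}
\bE_x\,\ex(\ip{x,\xi})f_{t,a}(\ip{x,v})=\int\widehat\varphi(t\theta-a)\Phi(\xi+\theta v)\,d\theta .
\end{equation}

\begin{prop}[Only low frequencies matter]\label{low}
Fix $\Lambda\ge1$, $a\in\bR$ and $r,\eta>0$, and let $t_0/2\le t\le1$. With probability at least $1-e^{-2n}$, for every $t$-regular $v\in\Omega\cap\ker B$ and every $|\xi|\le r$, the range $|\theta|>c_1\sqrt n$ contributes at most $\eta$ in absolute value to \eqref{fourier}.
\end{prop}

\begin{proof}
\emph{Intermediate frequencies.} For a small $\mu>0$, let $\cY$ consist of the $y$ with $|y|\le2n^2$ and $\omega(\theta y)\le2\mu\sqrt n$ for some $\theta\in[c_1\sqrt n,e^n]$. Let $y=y_0+g/\sqrt n$ and fix $\theta$ in this range. The coordinates of $\theta y$ are independent, and their densities modulo $1$ are at most $C$. If $\omega(\theta y)\le3\mu\sqrt n$, then some $j$ satisfies $\sum_i\dist(\theta y_i-\theta y_j,\bZ)^2\le18\mu^2n$. This has probability at most $n(C\mu)^{n-1}$. Letting $\theta$ run over a grid of mesh $n^{-2}$, we see that Lemma \ref{transfer} applies with $\varpi=n^4e^n(C\mu)^{n-1}$.

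If $\omega(\theta v)\le\mu\sqrt n$ for some $c_1\sqrt n\le|\theta|\le(1+|a|)/t$, then $v+tB_2^n\subset\cY$. For $\mu=\mu(\Lambda)$ small enough, the lemma excludes this outside an event of probability $e^{-3n}$. By (F2) there is then $\kappa=\kappa(\Lambda)>0$ such that $|\Phi(\xi+\theta v)|\le e^{-2\kappa n}$ throughout this range of $\theta$.

Put $N_0=e^{\kappa n}$. Fix a smooth $\chi_0:\bR\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and define $\psi$ by
\[
\widehat\psi(\theta)=\widehat\varphi(t\theta-a)\big(1-\chi_0(\theta/N_0)\big).
\]
The contribution to be estimated is $Z(v,\xi)+O(e^{-\kappa n})$, where $Z(y,\xi)=\bE_x\,\ex(\ip{x,\xi})\psi(\ip{x,y})$.

\emph{High frequencies.} The function $f_{t,a}-\psi$ is the convolution of $f_{t,a}$ with a Schwartz kernel at scale $1/N_0$. Since $h_t*h_{t'}=\pi h_{t+t'}$, we get
\[
|\psi|+t|\psi'|\le C(h_t+h_{t+1/N_0}).
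\]
Let $z$ and $z'$ be independent and uniform in $\eta'tB_2^n$ and $\eta'B_2^n$, where $\eta'\le1$. For each fixed $x$, we have $\bE|\ip{x,z}|^j\le C(\eta't)^j$ for $j=1,3$, and $\bE|\ip{x,z'}|\le\eta'$. Together with \eqref{cauchy} and $t$-regularity, this gives
\[
\bE|Z(v+z,\xi+z')-Z(v,\xi)|\le C\Lambda\eta'\le\eta/16
\]
for a small constant $\eta'$. If $|Z(v,\xi)|>\eta/2$, then $|Z(v+z,\xi+z')|\ge\eta/4$ with probability at least $3/4$. Hence half of $v+\eta'tB_2^n$ lies in
\[
\cY'=\Big\{y:\ \vol\{\xi\in(r+1)B_2^n:|Z(y,\xi)|\ge\eta/4\}\ge\tfrac12\vol(\eta'B_2^n)\Big\}.
\]
Apply Theorem \ref{high} with $\gamma/2$ in place of $\gamma$. By Markov's inequality, $\cY'$ satisfies the hypothesis of Lemma \ref{transfer} with $\varpi=2((r+1)/\eta')^ne^{-Ln}$, for any fixed $L$. A large $L$ makes the failure probability at most $e^{-3n}$.
\end{proof}

\begin{cor}\label{regular}
There is a constant $\Lambda$ such that, with probability at least $1-e^{-n}$, every $v\in\Omega\cap\ker B$ is $t_0$-regular.
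\end{cor}

\begin{proof}
For $v\in\Omega$, (F2) gives $\int_{|\theta|\le c_1\sqrt n}|\Phi(\theta v)|\,d\theta\le C$. Apply Proposition \ref{low} with $a=0$, $\xi=0$ and $\eta=1$, at all dyadic $t\in[t_0/2,1]$. It shows that a $t$-regular $v$ has $\cL_t(v)\le C'$, where $C'\ge1$ does not depend on $\Lambda$. Choose $\Lambda=C'$. By monotonicity of $s\cL_s(v)$, such a $v$ is $t/2$-regular. Every vector is $1$-regular, so induction applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distances}]
Suppose that $B$ has a column relation and $Q$ has none. By (F5), $Bw=b\one$ for an integer vector $(w,b)$ of bounded norm with $w\ne0$ and $\ip{R_n,w}\ne b$. The vector $w-\frac bd\one$ is bounded and lies in $\ker B$, so $\Delta_n\ge c$. This case contributes at most $C\eps\,\bP(\cF)$.

Otherwise, outside an event of probability $2e^{-n}\le t_0n^{-8}$, Proposition \ref{spread} and Corollary \ref{regular} show that $\rho(v_*)\ge n^{-2}$ and that $v_*/\rho(v_*)$ is $t_0$-regular. By \eqref{cauchy},
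\[
\bP\{\Delta_n\le\eps\mid B\}\le4\Lambda\big(\eps/\rho(v_*)+t_0\big).
\]
By Lemma \ref{deloc}, $\rho(v_*)\ge1/2$ outside an event of probability $n^{-10}$. Now integrate over $\cF$.
\end{proof}

\subsection{Almost-null left vectors}\label{sec:flat}

\begin{defn}
A matrix $A$ with $n$ columns is \emph{$(\alpha,\eta,\tau)$-flat} if $|u_T|\le\alpha|u|$ whenever $|u^\top A|\le\tau\sqrt n\,|u|$ and $|T|\le\eta n$.
\end{defn}

The projection argument in the next proof is related to those in \cite{TV,RVdeloc}.

\begin{lem}\label{flat}
For every $\alpha\in(0,1)$ there are $\eta,\tau,c>0$ such that $B$ and $Q$ are $(\alpha,\eta,\tau)$-flat with probability at least $1-e^{-cn}$.
\end{lem}

\begin{proof}
Let $A$ be $B$ or $Q$. Take $\mu>0$ small, put $l=\lfloor\mu n\rfloor$, and split the rows into blocks of sizes between $l$ and $2l$. Fix a block $J$ and a set $T$ with $|T|\le\eta n$, where $\eta\le\mu$. Condition on the rows outside $T\cup J$. Choose an $n\times(l-1)$ matrix $U$ whose columns are orthonormal and orthogonal to these rows and to $\one$. By (F1), $\|AU\|\le C\sqrt l$ with probability at least $1-e^{-l}$. In this proof $C,c$ do not depend on $\mu$.

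Fix a unit vector $u$ supported on $T$, and let $w=Ug$ with $g$ standard Gaussian in $\bR^{l-1}$. Put $\zeta(s)=\min(|s|,(\frac12-|s|)_+)$, so that $\dist(u_is,\bZ)\ge|u_i|\zeta(s)$. By (F2),
\[
\bE\exp(-2\pi^2|u^\top AU|^2)=\bE_g\prod_{i\in T}\Phi(u_iw)\le\bE_g\,e^{-cW^2},\qquad W^2=\frac1n\sum_{j<k}\zeta(w_j-w_k)^2 .
\]
The differences $w_j-w_k$ are centered Gaussians with variances at most $2$, and these variances add up to $n(l-1)$. Hence $\bE W^2\ge cl$. As $W$ is a $1$-Lipschitz function of $g$, Gaussian concentration bounds the right side by $e^{-cl}$. It follows that $\bP\{|u^\top AU|\le c\sqrt l\}\le e^{-cl}$.

Take a union bound over $T$, over $J$, and over a net of size $C^{\eta n}$ in the unit sphere of $\bR^T$. If $\eta$ is small in terms of $\mu$, then with probability at least $1-e^{-cl}$ we have $\|AU\|\le C\sqrt l$ and $|u_T^\top AU|\ge c\sqrt l\,|u_T|$ for all $T,J,u$.

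Now let $|u|=1$ and $|u^\top A|\le\tau\sqrt n$. Choose $J$ with $|u_J|^2\le2\mu$. Since $u^\top AU=u_T^\top AU+u_{J\setminus T}^\top AU$, we get $c\sqrt l\,|u_T|\le\tau\sqrt n+C\sqrt{l\mu}$. Choose $\mu$ and then $\tau$ small.
\end{proof}

Flatness remains typical when we also require $s_n(Q)$ to be very small.

\begin{lem}\label{nonflat}
For every $\alpha\in(0,\frac12]$ there are $\eta,\tau>0$ such that, for all $t\ge0$,
\[
\bP\{s_n(Q)\le t,\ Q\text{ is not }(\alpha,\eta,\tau)\text{-flat},\ \cO^c\}\le Cn^{-5}(t+t_0).
\]
\end{lem}

\begin{proof}
Choose $\eta$ and $\tau\le\alpha/2$ so that Lemma \ref{flat} holds for $(\alpha/2,\eta,4\tau)$. That lemma settles the case $t\ge1/n$, so let $t<1/n$. Let the unit vector $u$ witness that $Q$ is not flat. If $|u_j|\le\tau$, then deleting $u_j$ from $u$ shows that $Q$ with row $j$ removed is not $(\alpha/2,\eta,4\tau)$-flat. Call this event $\cF_j$. It holds for all but at most $K'=\lceil\tau^{-2}\rceil$ indices $j$.

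Let $u^*$ be a unit vector with $|(u^*)^\top Q|\le t$. Suppose that at most $K'$ coordinates of $u^*$ exceed $n^{-2}$ in absolute value. The corresponding rows then have smallest singular value $O(n^{-1/2})$, so they are dependent by (F5). By Lemma \ref{local}, this case has probability at most $e^{-cn}/M$. Otherwise some $j$ satisfies both $\cF_j$ and $|u_j^*|>n^{-2}$, and hence $\Delta_j\le n^2t$. Apply Theorem \ref{distances} and sum over $j$.
\end{proof}

For invertible $Q$, let $a_1,\dots,a_n$ be the columns of $Q^{-1}$, so that $|a_i|=1/\Delta_i$. Put $V=\|Q^{-1}\|_{\HS}/\sqrt n$, with $V=\infty$ if $Q$ is singular. If $Q$ is invertible and $(\alpha,\eta,\tau)$-flat, with singular values $s_j$ and left singular vectors $u^j$, then
\begin{equation}\label{ui}
\sum_{i\in T}|a_i|^2=\sum_js_j^{-2}|u^j_T|^2\le\alpha^2nV^2+\tau^{-2}\qquad\text{for }|T|\le\eta n .
\end{equation}
The following is a version of the invertibility via distance argument of \cite{RV}.

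\begin{lem}\label{tail}
For all $\eps\ge0$, we have $\bP\{s_n(Q)\le\eps/\sqrt n,\ \cO^c\}\le\bP\{V\ge1/\eps,\ \cO^c\}\le C(\eps+t_0)$.
\end{lem}

\begin{proof}
The first inequality is clear. For the second we may assume $\eps\le1$. Since $V\ge1/\eps$ implies $s_n(Q)\le\eps$, Lemma \ref{nonflat} lets us assume that $Q$ is $(\frac12,\eta,\tau)$-flat.

We claim that more than $\eta n$ indices satisfy $\Delta_i\le\sqrt2\,\eps$. If $Q$ is singular, take the support of a left null vector. Otherwise take $T=\{i:|a_i|^2\ge V^2/2\}$. If $|T|\le\eta n$, then \eqref{ui} would give $nV^2\le\frac34nV^2+\tau^{-2}$, contradicting $V\ge1$. The lemma now follows from Markov's inequality and Theorem \ref{distances}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:final}

Uniformity may be checked along subsequences, so we assume that $p$ converges. Let $\cI$ be the event that $Q$ is invertible. Then $\cI\subset\cO^c$, and $\bP(\cI)\to1$ by Lemmas \ref{local} and \ref{tail}.

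Fix $m\ge2$, and let the columns of $U$ form an orthonormal basis of $E_m$ determined by the first $n-m$ rows. Let $G$ be the $m\times m$ matrix with rows $R_i^\top U$, $i>n-m$. On $\cI$, the last $m$ columns of $Q^{-1}$ form the matrix $UG^{-1}$.

\begin{prop}[Gaussian limit]\label{gauss}
The matrix $G/\sigma$ converges in law to $\Gamma_m$. Moreover, if $t\to0$ and $t/t_0\to\infty$, then
\[
\bP\{s_m(G)\le t,\ \cI\}=(1+o(1))\,b_mt/\sigma,\qquad b_m=\sqrt2\;\Gamma(\tfrac{m+1}2)/\Gamma(\tfrac m2).
\]
\end{prop}

\begin{proof}
The first claim follows from (F3) and Lemma \ref{deloc}. For the second we isolate the last row, as in \cite{SSS,Gong}.

Let $G'$ consist of the first $m-1$ rows of $G$, let $z^\top$ be the last row, and put $\bar v=U^\top v_*\in\ker G'$. Write $\ip{R_n,v_*}=st$. Let $S$ be the pseudoinverse of $G'$, and let $\chi=(1+|z^\top S|^2)^{1/2}$. On $\cI$,
\[
G^{-1}=(S,\,0)+(st)^{-1}\,\bar v\,(-z^\top S,\,1).
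\]
The two summands have orthogonal ranges. Therefore
\begin{equation}\label{inverse}
\|G^{-1}\|_{\HS}^2=\|S\|_{\HS}^2+\frac{\chi^2}{s^2t^2},\qquad 0\le\|G^{-1}\|^2-\frac{\chi^2}{s^2t^2}\le\|S\|^2 .
\end{equation}
The last column of $G^{-1}$ has squared norm $(st)^{-2}$. By exchangeability of the last $m$ rows,
\[
\bP\{s_m(G)\le t,\ \cI\}=m\,\bE W,\qquad W=\frac{\one_\cI\,\one\{\|G^{-1}\|\ge1/t\}}{s^2t^2\|G^{-1}\|_{\HS}^2}\le\min(1,s^{-2})\le C\varphi(s).
\]

Call $B$ \emph{typical} if it has rank $n-1$, has no column relation, and satisfies the conclusions of Proposition \ref{spread}, Lemma \ref{deloc} and Corollary \ref{regular}. This has probability $1-o(1)$. By Theorem \ref{distances}, atypical $B$ contribute to $\bE W$ at most
\[
C\sum_{j\ge0}4^{-j}\,\bP\{\Delta_n\le2^jt,\ B\text{ atypical},\ \cC^c\}=o(t).
\]
For typical $B$, the vector $v_*$ is $t_0$-regular and lies in $\Omega$, and $\cI$ is the event $s\ne0$.

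Let $\nu_n$ be the law of $(G',z,s)$, restricted to typical $B$ and weighted by $\varphi(s)/t$. Its Fourier transform at $(\Xi,\xi,a)$ is
\[
\bE\Big[\one\{B\text{ typical}\}\,\ex(\ip{\Xi,G'})\;\bE_x\,\ex(\ip{x,U\xi})f_{t,a}(\ip{x,v_*})\Big].
\]
The inner expectation is bounded, by regularity. By Proposition \ref{low}, up to an error that tends to zero in probability, it equals
\[
\int_{|\theta|\le c_1\sqrt n}\widehat\varphi(t\theta-a)\,\Phi\big(U(\xi+\theta\bar v)\big)\,d\theta .
\]
By (F2) and the definition of $\Omega$, the integrand is at most $C_\xi e^{-c\theta^2}$. So (F3) and dominated convergence show that this integral is
\[
\frac{\widehat\varphi(-a)}{\sigma\sqrt{2\pi}}\exp\big(-2\pi^2\sigma^2(|\xi|^2-\ip{\xi,\bar v}^2)\big)+o(1).
\]
Now $G'/\sigma$ is asymptotically standard Gaussian, and the line $\bR\bar v$ depends continuously on a full-rank $G'$. By L\'evy's continuity theorem, $\nu_n$ converges weakly to the following finite measure $\nu$: the matrix $G'/\sigma$ is standard Gaussian, $z/\sigma$ is standard Gaussian in the row space of $G'$, and $s$ is independent with density $\varphi(s)/(\sigma\sqrt{2\pi})$.

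The function $W/\varphi(s)$ is bounded. By \eqref{inverse}, it converges to $\chi^{-2}\one\{|s|\le\chi\}/\varphi(s)$ uniformly near $\nu$-almost every point. Hence
\[
\frac{\bE W}{t}\longrightarrow\frac{2\,\bE\chi^{-1}}{\sigma\sqrt{2\pi}},
\]
where the last expectation is over Gaussian $(G',z)$. There $\chi^2-1$ has the law of $g^\top(G'G'^\top/\sigma^2)^{-1}g$, which is a ratio of independent chi-square variables with $m-1$ and $2$ degrees of freedom. Thus $\chi^{-2}$ has the Beta$(1,\frac{m-1}2)$ law, and $\bE\chi^{-1}=\frac{\sqrt\pi}2\,\Gamma(\frac{m+1}2)/\Gamma(\frac m2+1)$. Multiplying by $m$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\gamma=1/4$. Since $Q$ is singular on $\cO$, Lemma \ref{local} reduces the theorem to
\[
\bP\{s_n(Q)\le\sigma\eps/\sqrt n,\ \cO^c\}=(1+o(1))F(\eps)+o(\beta_n).
\]
If $\eps\le n^{3/2}/M$, both sides are $o(\beta_n)$ by Lemma \ref{tail}. So assume $\eps/t_0\to\infty$. By the same lemma, we may replace $\cO^c$ by $\cI$ at a cost $O(t_0)$. We may also assume that $\eps$ has a finite limit $\eps_\infty$, since the case $\eps\to\infty$ then follows by monotonicity.

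Fix a small $\alpha>0$, take $\eta,\tau$ from Lemma \ref{nonflat}, and fix $m\ge1/(\eta\alpha^4)$. Let $I$ be a uniformly random $m$-subset of $\{1,\dots,n\}$, independent of $Q$. On $\cI$ put
\[
Y=\Big\|\frac1n\sum_{i=1}^na_ia_i^\top\Big\|=\frac1{n\,s_n(Q)^2},\qquad Y_m=\Big\|\frac1m\sum_{i\in I}a_ia_i^\top\Big\| .
\]
By exchangeability, $Y_m$ has the same law on $\cI$ as $1/(m\,s_m(G)^2)$.

Suppose $Q$ is flat, and let $T=\{i:|a_i|^2>V^2/\eta\}$, so that $|T|\le\eta n$. We bound the terms in $T$ by \eqref{ui}. For the other terms we bound the variance of the sample mean in the Hilbert--Schmidt norm, using $\frac1n\sum_{i\notin T}|a_i|^4\le V^4/\eta$. This gives
\[
\bE_I|Y_m-Y|\le2\Big(\alpha^2V^2+\frac1{\tau^2n}\Big)+\frac{V^2}{\sqrt{\eta m}}\le3\alpha^2V^2+\frac2{\tau^2n}.
\]
The event $|Y_m-Y|>\alpha(\sigma\eps)^{-2}$ forces $s_n(Q)\le\eps/\sqrt\alpha$. So non-flat matrices contribute $o(\eps)$ to it, by Lemma \ref{nonflat}. Markov's inequality and Lemma \ref{tail} now yield
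\[
\bP\{|Y_m-Y|>\alpha(\sigma\eps)^{-2},\ \cI\}\le\bE\big[\min(1,3\alpha\eps^2V^2)\one_\cI\big]+o(\eps)\le C\sqrt\alpha\,\eps+o(\eps),
\]
where $C$ is independent of $\alpha$ and $m$. Up to this error, $\bP\{s_n(Q)\le\sigma\eps/\sqrt n,\ \cI\}$ lies between the two numbers
\[
P_\pm=\bP\Big\{s_m(G)\le\frac{\sigma\eps}{\sqrt{(1\pm\alpha)m}},\ \cI\Big\}.
\]

Apply Proposition \ref{gauss}. If $\eps_\infty>0$, then $P_\pm\to\bP\{s_m(\Gamma_m)\le\eps_\infty/\sqrt{(1\pm\alpha)m}\}$. If $\eps_\infty=0$, then $P_\pm/\eps\to b_m/\sqrt{(1\pm\alpha)m}$. Let $m\to\infty$ and then $\alpha\to0$. In the first case we conclude by \eqref{edelman}. In the second we use $b_m/\sqrt m\to1$ and $F(\eps)/\eps\to1$.
\end{proof}

\section{High frequencies of combinatorial statistics}\label{sec3}

We derive Theorem \ref{high} from a counting statement, Proposition \ref{count}, which is proved in Section \ref{sec:count}. Decreasing $\kappa$ only strengthens the theorem, so assume $N_0:=e^{\kappa n}\le\sqrt M$. Let $k$ be an even integer with $k=(1+o(1))C_*n/\log n$, where $C_*$ is a large constant. In this section,
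\[
\delta=\sqrt{N_0}/M,\qquad\lambda=N_0/(4kM).
\]
Both $\lambda$ and $\delta/\lambda$ are exponentially small. Coefficient vectors $\ell,\theta$ are row vectors.

\begin{defn}
An $r\times n$ matrix $A$ is \emph{admissible} if each row has distance at least $\delta$ from the span of the others. In that case, let $\cD(A)$ be the set of $x\in\{0,1\}^n$ with $|x-\ell A|\le\delta$ for some $\ell\in[-1,1]^r$. Otherwise put $\cD(A)=\emptyset$.

The \emph{support} of $\ell\in\bR^r$ will mean $\{i:|\ell_i|\ge\lambda\}$. We call $A$ \emph{$m$-sparse} if $\ell$ has support of size less than $m$ whenever $\|\ell A-x\|_\infty\le n\delta$ for some $x\in\{0,1\}^n$.
\end{defn}

\begin{prop}[Points near a random subspace]\label{count}
Let $A$ have $r$ independent uniform rows from the slice, where $1\le r\le k$, and let $D=|\cD(A)|$. The following hold for large $n$, uniformly in $r$.
\begin{itemize}
\item[(i)] For every $m\ge1$, the probability that $A$ is admissible and not $m$-sparse is at most $(C/m)^{cn}$, where $C,c$ depend only on $p_0$.
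\item[(ii)] For every fixed $s\ge1$, we have $\bE\max(1,D/n^{1+\gamma/2})^{sk}\le2$.
\end{itemize}
\end{prop}

\subsection{Deriving Theorem \ref{high} from Proposition \ref{count}}

Let $Z=\bE_x\,a(x)\psi(\ip{x,y_0+g/\sqrt n})$, and let $X$ have $k$ independent uniform rows from the slice. Expand $|Z|^k$ by Fourier inversion, and average over $g$ before taking absolute values. This gives
\begin{equation}\label{moment}
\bE|Z|^k\le2^k\,\bE\int_\Theta\exp(-2\pi^2|\theta X|^2/n)\,d\theta,\qquad\Theta=\{\theta\in\bR^k:N_0\le|\theta_i|\le M/n^{1+\gamma}\ \forall i\}.
\end{equation}
The region $|\theta X|>n^2$ contributes at most $(4M)^ke^{-n^3}$, and we discard it.

\emph{Choice of a basis.} Choose $I\subset\{1,\dots,k\}$ to maximize $\delta^{-|I|}$ times the volume of the parallelepiped spanned by the rows in $I$. Let $A$ consist of these rows, and put $r=|I|\ge1$ and $j=k-r$. Deleting a row from $I$ cannot increase this quantity, so $A$ is admissible. Nor can adding or exchanging a row. Hence every other row $X_l$ satisfies $|X_l-\ell^lA|\le\delta$ for some $\ell^l\in[-1,1]^r$, that is, $X_l\in\cD(A)$.

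\emph{Sparse bases leave many dependent rows.} Fix $m$. Suppose that $A$ is $m$-sparse and that some $\theta\in\Theta$ has $|\theta X|\le n^2$. The vector $\vartheta=(\theta_i)_{i\in I}+\sum_{l\notin I}\theta_l\ell^l$ satisfies $|\vartheta A|\le n^2+kM\delta\le2kM\delta$. So $\vartheta/(2kM)$ and all the $\ell^l$ have supports of size less than $m$. An index $i\in I$ outside all these supports would satisfy $|\theta_i|\le3kM\lambda<N_0$, which is impossible. Thus $r\le m(j+1)$, and so $j\ge k/(3m)$.

\emph{The Gaussian integral.} Let $\delta_i$ be the distance from the $i$-th row of $A$ to the span of the preceding rows, and put $w(A)=\prod_{i\le r}\sqrt n/\max(\delta,\delta_i)$. Integrating \eqref{moment} over $(\theta_i)_{i\in I}$ gives at most $w(A)$. Each other variable contributes a factor at most $2M/n^{1+\gamma}$. Given $A$, each other row lies in $\cD(A)$ with probability at most $D/M$. So the contribution of a fixed set $I$ to the expectation in \eqref{moment} is at most
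\begin{equation}\label{oneI}
\bE\Big[w(A)\Big(\frac{2D}{n^{1+\gamma}}\Big)^j\Big(\one\{j\ge k/(3m)\}+\one\{A\text{ admissible, not $m$-sparse}\}\Big)\Big].
\end{equation}

We claim that $\bE\,w(A)^{1+\kappa/4}\le C^k$ for $r$ independent uniform rows. Let $c_2=c_2(\kappa)$ be small, and fix a subspace of dimension at most $k$. Its ball of radius $\sqrt n$ has a $c_2\sqrt n$-net of size $(3/c_2)^k=e^{o(n)}$. Two $0/1$ vectors within $2c_2\sqrt n$ of the same net point differ in at most $16c_2^2n$ places. So at most $e^{\kappa n/8}$ points of the cube lie within $c_2\sqrt n$ of the subspace. Given the preceding rows, each factor of $w(A)^{1+\kappa/4}$ therefore has expectation at most
\[
c_2^{-1-\kappa/4}+(\sqrt n/\delta)^{1+\kappa/4}\,e^{\kappa n/8}/M\le C,
\]
because $M\le e^n$. This proves the claim.

\emph{Conclusion.} Define $s$ by $(1+\kappa/4)^{-1}+2/s=1$. By H\"older's inequality and Proposition \ref{count}, the quantity \eqref{oneI} is at most $C^k\big(n^{-\gamma k/(6m)}+(C/m)^{cn/s}\big)$. There are $2^k$ sets $I$, and $k=o(n)$. Markov's inequality gives
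\[
\bP\{|Z|\ge\eta\}\le e^{o(n)}\Big(e^{-\gamma C_*n/(7m)}+(C/m)^{cn/s}\Big).
\]
Choosing first $m$ and then $C_*$ large proves Theorem \ref{high}. \qed

\subsection{Proof of Proposition \ref{count}}\label{sec:count}

Call a random vector in $\{0,1\}^r$ \emph{balanced} if its coordinates are independent with means in $[p_0/2,1-p_0/2]$. A \emph{test of size $\varpi$} is a subset of $\{0,1\}^r$ that contains every balanced vector with probability at most $\varpi$. For an $r$-set $T$ of columns, let $A_T$ be the corresponding square submatrix. The column exposure below also appears in the appendix to \cite{Tran} by Jain, Sah and Sawhney.

\begin{lem}\label{tests}
Attach to each nonsingular $r\times r$ matrix at most $N$ tests of size $\varpi$. The probability that, for some $T$, one of the tests attached to $A_T$ contains all columns of $A$ is at most $e^{o(n)}N\varpi^{\lfloor p_0n/4\rfloor}$.
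\end{lem}

\begin{proof}
There are $\binom nr=e^{o(n)}$ sets $T$. Reveal $A_T$, and then $\lfloor p_0n/4\rfloor$ further columns one at a time. At most $p_0n/2$ columns are revealed in all, so each new column is balanced given the earlier ones.
\end{proof}

We produce tests from the following version of an inequality of Hal\'asz \cite{Hal}.

\begin{lem}\label{halasz}
Let $P$ be a $u\times r$ matrix and $\eps>0$. Suppose that $P$ has $m$ disjoint sequences of $u'$ columns, in each of which every column has distance at least $\eps$ from the span of its predecessors. Then, for balanced $y$ and all $b\in\bR^u$,
\[
\bP\{\|Py-b\|_\infty\le\eps\}\le e^u(C/\sqrt m)^{u'}.
\]
\end{lem}

\begin{proof}
Let $P_i$ be the columns of $P$, and let $g$ be standard Gaussian in $\bR^u$. The probability is at most
\[
e^u\,\bE\exp\Big(-\frac{|Py-b|^2}{2\eps^2}\Big)\le e^u\,\bE_g\prod_i\exp\Big(-c\dist\Big(\frac{\ip{g,P_i}}{2\pi\eps},\bZ\Big)^2\Big).
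\]
By H\"older's inequality, it suffices to treat the product over one sequence, with $cm$ in place of $c$. Given its predecessors, $\ip{g,P_i}/\eps$ is Gaussian with variance at least $1$. So each factor has conditional expectation at most $C/\sqrt m$.
\end{proof}

From now on $A$ is admissible and $T$ maximizes $|\det A_T|$. By Cramer's rule, all entries of $A_T^{-1}A$ lie in $[-1,1]$. Here $x_T$ denotes the restriction of $x$ to $T$.

\begin{proof}[Proof of Proposition \ref{count}(i)]
Suppose that $\|\ell A-x\|_\infty\le n\delta$ and that $\ell$ has support of size at least $m$. For $\varsigma\in\{\pm1\}^r$, put $\ell^\varsigma=(x_T+n\delta\varsigma)A_T^{-1}$. Then $\|\ell^\varsigma A-x\|_\infty\le(2r+1)n\delta\le n^2\delta$.

Let $|\ell_i|\ge\lambda$. Either $|(x_TA_T^{-1})_i|\ge\lambda/2$, or some entry in column $i$ of $n\delta A_T^{-1}$ has absolute value at least $\lambda/(2r)$. In both cases $|\ell^\varsigma_i|\ge\lambda/n$ for at least half of the $\varsigma$. Hence some $\ell^\varsigma$ has at least $m/2$ coordinates of absolute value at least $\lambda/n\ge n^2\delta$.

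By Lemma \ref{halasz} with $u=1$, the set $\{y:\dist(\ell^\varsigma y,\{0,1\})\le n^2\delta\}$ is a test of size $C/\sqrt m$. It contains all columns of $A$. Given $A_T$, there are at most $4^r$ candidates for $\ell^\varsigma$, so Lemma \ref{tests} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}(ii)]
To $x\in\cD(A)$ associate the \emph{form} $\ell^x=x_TA_T^{-1}$. If $|x-\ell A|\le\delta$ with $\ell\in[-1,1]^r$, then $\|(\ell^x-\ell)A\|_\infty\le r\delta$. Using admissibility for the second bound, we get
\begin{equation}\label{forms}
\|\ell^xA-x\|_\infty\le n\delta,\qquad|\ell^x|\le n^2 .
\end{equation}
In particular there are $D$ distinct forms. They belong to a list of $2^r$ vectors determined by $A_T$.

We need a stable version of Odlyzko's observation \cite{Od}:
\begin{equation}\label{odlyzko}
\text{at most $2^j$ forms are within $\ell_\infty$-distance $n^{-3}$ of a given $j$-dimensional subspace.}
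\end{equation}
Indeed, multiplying by $A_T$ turns these forms into distinct $0/1$ vectors within $\ell_\infty$-distance $n^{-2}$ of a $j$-dimensional subspace $E$. A minor of maximal volume gives $j$ coordinates such that, on $E$, the $\ell_\infty$-norm is at most $j$ times their maximum. Two of our vectors that agree on these coordinates differ everywhere by at most $2(j+1)n^{-2}<1$, so they are equal.

\emph{Step 1: $\bP\{D>n^{1+\gamma/2}\}\le(o(1))^n$.} This step parallels the analysis of row supports in \cite[Theorem 3.1]{HSW}. Let $l=\lfloor(\log n)^{1/3}\rfloor$. By (i) we may assume that $A$ is $l$-sparse. Choose forms greedily, each having two coordinates of absolute value at least $n^{-3}$ outside the supports of the earlier ones.

Suppose the process stops before $l$ forms are chosen, and let $S$ be the union of their supports, so that $|S|\le l^2$. Every form is then within $\ell_\infty$-distance $n^{-3}$ of a vector that vanishes outside $S$ and one more coordinate. By \eqref{odlyzko}, $D\le n2^{l^2+1}\le n^{1+\gamma/2}$.

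Otherwise, consider the set of $y$ at which all $l$ forms are within $n\delta$ of $\{0,1\}$. It contains every column of $A$. Truncating a form to its support changes its values by at most $n\lambda$, which is exponentially small. Reveal a balanced $y$ on the successive supports. At each stage the two new large coordinates give the truncated form at least three values separated by $n^{-3}$, and at most two of these can be allowed. So the set is a test of size $(1-p_0^2/4)^l$. There are at most $2^{rl}$ choices of forms, and Lemma \ref{tests} bounds the probability by $e^{-cln}$.

\emph{Step 2: for a large constant $m_0$ and all $u\ge1$,}
\begin{equation}\label{large}
\bP\{D>D_u\}\le e^{-cun},\qquad D_u=(2n)^{m_0}2^{(m_0+1)u}.
\end{equation}
Assume $D>D_u$. We construct a matrix $P$ whose $u$ rows are forms, and disjoint $u$-sets of columns $T_1,\dots,T_{m_0}$ with $|\det P_{T_a}|\ge n^{-3u}$ for all $a$.

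Suppose this has been done with $j<u$ rows. Given a form $\ell$, consider $a=1,\dots,m_0$ in turn. Look for an index $i_a$, outside $T_1\cup\dots\cup T_{m_0}\cup\{i_1,\dots,i_{a-1}\}$, at which $\ell-\ell_{T_a}P_{T_a}^{-1}P$ has absolute value at least $n^{-3}$. If all these indices exist, append $\ell$ to $P$ and $i_a$ to $T_a$. The Schur complement formula gives the required determinant bounds.

If some index does not exist, then $\ell$ is within $\ell_\infty$-distance $n^{-3}$ of the span of the rows of $P$, the $m_0j$ coordinate vectors already used, and fewer than $m_0$ further coordinate vectors. By \eqref{odlyzko}, at most $n^{m_0}2^{(m_0+1)j+m_0}\le D_u$ forms fail in this way. So the construction continues.

By \eqref{forms}, the columns of $P$ have norm at most $n^3$. Within each $T_a$, the distances of the columns from the spans of their predecessors have product at least $n^{-3u}$. Hence at least $u/2$ of them are at least $n^{-9}$. Keep only these columns, and apply Lemma \ref{halasz} to each $b\in\{0,1\}^u$. It shows that the set of $y$ with $Py$ within $\ell_\infty$-distance $n^{-9}$ of $\{0,1\}^u$ is a test of size $(2e)^u(C/\sqrt{m_0})^{u/2}\le e^{-u}$. This test contains all columns of $A$, and there are at most $2^{ru}$ choices of $P$. Lemma \ref{tests} gives \eqref{large}.

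\emph{Step 3: the moment.} We have
\[
\bE\big[D^{sk}\one\{D>n^{1+\gamma/2}\}\big]\le D_1^{sk}\,\bP\{D>n^{1+\gamma/2}\}+\sum_{u\ge1}D_{u+1}^{sk}\,\bP\{D>D_u\}.
\]
Since $k=O(n/\log n)$, we have $D_u^{sk}=e^{O(n)+o(un)}$. The geometric mean of the bounds from Steps 1 and 2 gives $\bP\{D>D_u\}\le(o(1))^ne^{-cun/2}$. So the right side tends to zero, which proves (ii).
\end{proof}

\section{Concluding remarks}\label{sec4}

\subsection{Sparse rows}

Our proof needs $\min(d,n-d)$ to be of order $n$. Ferber, Kwan and Sauermann \cite{FKS} showed that $Q$ is invertible with high probability once $\min(d,n-d)\ge(1+c)\log n$. In that range, even the expected order $\sqrt d/n$ of $s_n(Q)$ appears to be open; see \cite{LLY}.

\begin{ques}
Does Theorem \ref{main} hold for all $(1+c)\log n\le d\le n/2$?
\end{ques}

\subsection{Singularity without a local cause}

Lemma \ref{tail} shows that $Q$ is singular outside $\cO$ with probability at most $n^{1+o(1)}/M$. Our method stops there, because at the scale $n/M$ the rows of $B$ themselves affect the distribution of $\ip{x,v_*}$.

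\begin{ques}
Is $\bP\{Q\text{ is singular},\ \cO^c\}\le e^{-cn}/M$ when $d=n/2$?
\end{ques}

\begin{thebibliography}{99}\small
\bibitem{Ed} A. Edelman, Eigenvalues and condition numbers of random matrices, \emph{SIAM J. Matrix Anal. Appl.} 9 (1988).
\bibitem{FJLS} A. Ferber, V. Jain, K. Luh and W. Samotij, On the counting problem in inverse Littlewood--Offord theory, arXiv:1904.10425.
\bibitem{FKS} A. Ferber, M. Kwan and L. Sauermann, Singularity of sparse random matrices: simple proofs, arXiv:2011.01291.
\bibitem{Gong} S. Gong, The Spielman--Teng bound with the optimal exponential rate, arXiv:2612.05941.
\bibitem{Haj} J. H\'ajek, Limiting distributions in simple random sampling from a finite population, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 5 (1960).
\bibitem{Hal} G. Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, \emph{Period. Math. Hungar.} 8 (1977).
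\bibitem{HC} H. He and G. Cheng, The smallest singular value of a random sign matrix: the Spielman--Teng conjecture, arXiv:2611.32090.
\bibitem{HSW} X. Hu, Z. Song and X. Wu, Sharp singularity asymptotics for discrete random matrices, arXiv:2609.39463.
\bibitem{Jain} V. Jain, Approximate Spielman--Teng theorems for the least singular value of random combinatorial matrices, arXiv:1904.10592.
\bibitem{JSS} V. Jain, A. Sah and M. Sawhney, Sharp invertibility of random Bernoulli matrices, arXiv:2010.06553.
\bibitem{KST} M. Kwan, B. Sudakov and T. Tran, Anticoncentration for subgraph statistics, \emph{J. London Math. Soc.} 99 (2019).
\bibitem{LLY} D. Li, A. E. Litvak and T. Yu, An upper bound on the smallest singular value of dense random combinatorial matrices, arXiv:2604.12233.
\bibitem{Ng} H. H. Nguyen, On the singularity of random combinatorial matrices, \emph{SIAM J. Discrete Math.} 27 (2013).
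\bibitem{Od} A. M. Odlyzko, On subspaces spanned by random selections of $\pm1$ vectors, \emph{J. Combin. Theory Ser. A} 47 (1988).
\bibitem{Rog} B. A. Rogozin, On the increase of dispersion of sums of independent random variables, \emph{Theory Probab. Appl.} 6 (1961).
\bibitem{Roos} B. Roos, New inequalities for permanents and hafnians and some generalizations, preprint (2019).
\bibitem{RV} M. Rudelson and R. Vershynin, The Littlewood--Offord problem and invertibility of random matrices, \emph{Adv. Math.} 218 (2008).
\bibitem{RVdeloc} M. Rudelson and R. Vershynin, Delocalization of eigenvectors of random matrices with independent entries, \emph{Duke Math. J.} 164 (2015).
\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney, On the Spielman--Teng conjecture, arXiv:2405.20308.
\bibitem{TV} T. Tao and V. Vu, Random matrices: the distribution of the smallest singular values, \emph{Geom. Funct. Anal.} 20 (2010).
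\bibitem{Tik} K. Tikhomirov, Singularity of random Bernoulli matrices, \emph{Ann. of Math.} 191 (2020).
\bibitem{Tran} T. Tran, The smallest singular value of random combinatorial matrices, arXiv:2007.06318.
\end{thebibliography}

\end{document}
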